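\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\pp}{\boldsymbol{\pi}}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sym}{\mathrm{Sym}}
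\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Algebraicity of Spin $L$-functions]{Algebraicity of Spin $L$-functions for $\mathrm{GSp}_6$ in all cohomological weights, and for $\mathrm{GSp}_{2g}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be associated to a holomorphic cuspidal Siegel eigenform on $\mathrm{PGSp}_6$ of any level and any cohomological weight, balanced or not. We prove algebraicity and Galois equivariance of $L(s,\pi\otimes\chi,\Spin)$ at every critical point and for every Dirichlet character $\chi$. A single period suffices. When the Spin lift of $\pi$ is cuspidal, it is the Petersson norm of a Siegel modular form of genus $4$. We also prove algebraicity of the noncentral critical values in every genus $g\ge3$, over totally real fields and with Artin twists, for Spin-regular forms with a Steinberg component.
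\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper expresses all critical values of the twisted Spin $L$-functions of cohomological Siegel eigenforms on $\mathrm{PGSp}_6$ in terms of Petersson norms. Under local hypotheses, we also treat forms of higher genus.

\subsection{Context and main results}
Algebraicity theorems for the Spin $L$-function of $\GSp_{2g}$ have come from integral representations, one genus at a time.
\begin{itemize}
\item $g=1$: This is classical work of Manin and Shimura; see \cite{Sh76}.
\item $g=2$: Harris \cite{Har04} obtained results by means of coherent cohomology.
\item $g=3$: Eischen, Rosso, and Shah \cite[Theorem 1.1.2]{ERS} used Pollack's integral \cite{Pol}. They treat scalar weight $2r\ge12$, level $\Gamma^0(M)$, real characters, and the points $4\le s\le r-2$. They assume that a Fourier coefficient indexed by a maximal quaternion order is nonzero. For progress on that assumption, see \cite{BD,Was,AD}.
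\end{itemize}
The case $g\ge4$ is listed as open in \cite{ERS}.

Throughout, $\pi$ is a cuspidal automorphic representation of $\GSp_{2g}$ with trivial central character, as in \cite{ERS}. It is associated to a holomorphic eigenform $\phi$ of weight $k_1\ge\dots\ge k_g\ge g+1$. We write $\Q(\pi)$ for its field of Hecke eigenvalues and $\pi^\sigma$ for its conjugate by $\sigma\in\Aut(\C)$. All $L$-functions are centered at $1/2$. We write $\pp=3.14\ldots$, and $\g(\chi)$ for the Gauss sum of $\chi$.

The \emph{Spin weights} of $\pi$ are the $2^g$ numbers $\frac12\sum_i\pm(k_i-i)$. Let $m_0$ be their least absolute value and $w$ the sum of the positive ones. The critical points are $1-m_0,2-m_0,\dots,m_0$. For $g=3$ the sum $k_1+k_2+k_3$ is even, and
\[
m_0=\tfrac12|k_1-k_2-k_3+4|,\qquad w=\max(k_1+k_2+k_3-6,\ 2k_1-2).
\]
The weight is \emph{balanced} if $k_1+4<k_2+k_3$ and \emph{unbalanced} if $k_1+4>k_2+k_3$. In case of equality there are no critical points. The weights in \cite{ERS} are balanced.

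\begin{thm}[Algebraicity in genus $3$]\label{thm:main}
Let $\pi$ be a representation of $\GSp_6(\A_\Q)$ as above, of any level, with $m_0\ge1$. There are a positive integer $D$ and cuspidal Siegel eigenforms $f_j$, with algebraic Fourier coefficients and with genera adding up to at most $4$, such that the following holds. Put
\[
\Omega=\sqrt D\prod_j\langle f_j,f_j\rangle,\qquad \Omega_\sigma=\sigma(\sqrt D)\prod_j\langle f_j^\sigma,f_j^\sigma\rangle .
\]
Let $\chi$ be any Dirichlet character, $S$ a finite set of primes outside which $\pi$ and $\chi$ are unramified, and $m$ any critical point. Then for all $\sigma\in\Aut(\C)$,
\begin{equation}\label{eq:main}
\sigma\left(\frac{L^S(m,\pi\otimes\chi,\Spin)}{\pp^{4m+w}\,\g(\chi)^4\,\Omega}\right)
=\frac{L^S(m,\pi^\sigma\otimes\chi^\sigma,\Spin)}{\pp^{4m+w}\,\g(\chi^\sigma)^4\,\Omega_\sigma}.
\end{equation}
In particular, these quotients are algebraic.

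If the Spin lift of $\pi$ to $\GL_8$ is cuspidal, one can take $\Omega=\langle f,f\rangle$ for a single form $f$ of genus $4$ with Fourier coefficients in $\Q(\pi)$. In that case
\[
\frac{L^S(m,\pi\otimes\chi,\Spin)}{\pp^{4m+w}\,\g(\chi)^4\,\langle f,f\rangle}\in\Q(\pi,\chi).
\]
\end{thm}

The form $f$ has weight $(l_1+1,\dots,l_4+4)$, where $l_1>\dots>l_4$ are the positive Spin weights. Its standard $L$-function is $\zeta(s)L(s,\pi,\Spin)$. Comparing with \cite{ERS} at one value gives the dependence on $\chi$ anticipated there.

\begin{cor}\label{cor:ERS}
Let $\phi$ satisfy the hypotheses of \cite[Theorem 1.1.2]{ERS}, and let $\natural$ denote complex conjugation of Fourier coefficients. Then \eqref{eq:main} holds, for all $\chi$ and all critical $m$, with $\Omega=\langle\phi^\natural,\phi\rangle$ and $\Omega_\sigma=\langle(\phi^\sigma)^\natural,\phi^\sigma\rangle$.
\end{cor}

Over a totally real field there are Spin weights at each real place, and we define $m_0$ and $w$ using all of them.

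\begin{thm}[Algebraicity in every genus]\label{thm:genus}
Let $F$ be totally real of degree $d$, let $g\ge3$, and put $n=2^{g-1}$. Let $\pi$ be a representation of $\GSp_{2g}(\A_F)$ as above. Assume that its Spin weights are distinct at each real place and that it is a twist of the Steinberg representation at some finite place. Let $\varrho$ be an Artin representation of $\Gal(\overline F/F)$ on which all complex conjugations act by the same scalar $(-1)^\epsilon$. Let $S$ be a finite set of rational primes containing $2$ and those above which $F$, $\pi$, or $\varrho$ ramifies. For critical $m$, consider
\begin{equation}\label{eq:genus}
\frac{L^S(m,\pi\otimes\varrho,\Spin)}{\g(\det\varrho)^n\,(\pp^{ndm+w}\,\Omega)^{\dim\varrho}}.
\end{equation}
\begin{enumerate}
\item Suppose $g\equiv0,3\pmod4$. There are integers $a_i$ and Hilbert--Siegel cusp forms $f_i$ of genus $n$ over totally real extensions of $F$, depending only on $\pi$, with the following property. For $\Omega=\prod_i\langle f_i,f_i\rangle^{a_i}$ and every critical $m$, the quotient \eqref{eq:genus} lies in $\Q(\pi,\varrho)$ and is $\Aut(\C)$-equivariant.
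\item Suppose $g\equiv1,2\pmod4$. There are $\Omega^\pm\in\C^\times$, depending only on $\pi$, such that \eqref{eq:genus} is algebraic for every critical $m\ne1/2$, where $\Omega=\Omega^\pm$ and $\pm=(-1)^{m-1/2+\epsilon}$. It lies in $\Q(\pi,\varrho)$ if $\dim\varrho=1$.
\end{enumerate}
\end{thm}

\subsection{Connections with Deligne's conjecture}
For a motive with $L$-function $L(s,\pi,\Spin)$, Deligne's conjecture \cite{De79} predicts the dependence on $m$ and $\chi$ found in \eqref{eq:main}. What remains of the conjecture is to compare $\pp^w\Omega$ with the motivic periods. One should not expect $\langle\phi,\phi\rangle$ to be the period in unbalanced weights. For forms of Miyawaki type, built from elliptic newforms $h$ and $\mu$, our $\Omega$ is $\langle h,h\rangle\langle\mu,\mu\rangle$ in balanced weights and $\langle h,h\rangle^2$ in unbalanced ones (Section \ref{sec:proofmain}).

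\subsection{The approach}
We do not use an integral for the Spin $L$-function. We realize it instead as a factor of the \emph{standard} $L$-function of a holomorphic form of genus $2^{g-1}$. For $g=3$ this uses the triality lift of Chenevier and Gan \cite{CG}. In general it uses the Galois representations of Kret and Shin \cite{KS} and potential automorphy. Whether the weight is balanced affects only the weight of the new form.

The doubling method then reaches half of the critical values, those for which $(-1)^m\chi(-1)$ has a prescribed sign. Quadratic twists show that the other half also share a period. A residue of the same Eisenstein series, at a point which is not critical for the standard $L$-function, identifies the two periods.

The method also works at the edge $s=1$, where the Eisenstein series need not be holomorphic. We remove the obstructing Fourier coefficients by a choice of section at an auxiliary prime, which is supplied by Chebotarev's theorem.

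We use Arthur's classification \cite{Art}, directly and through \cite{CG,KS,Xu}. It depends on the twisted weighted fundamental lemma, for which see \cite{HD}.

\subsubsection{Organization of the paper}
Section \ref{sec:setting} fixes conventions and introduces regular orthogonal representations of $\GL_{2n}$. Section \ref{sec:forms} attaches Siegel modular forms to them and states Theorem \ref{thm:orth} on their critical values. Section \ref{sec:Eis} studies the Eisenstein series, and Section \ref{sec:orth} proves Theorem \ref{thm:orth}. Section \ref{sec:spin} deduces the results above.

\subsubsection{Questions left open}
We do not identify $\Omega$ with a motivic period, so we do not prove Deligne's conjecture itself. We compare $\Omega$ with the norm of $\phi$ only in Corollary \ref{cor:ERS}. Nontrivial central characters are not treated. The center is omitted in Theorem \ref{thm:genus}(2) because the factors produced by Brauer induction may vanish there.

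\subsection{Relation to other work}
Critical values of Miyawaki lifts were studied in \cite{Heim,CV}. Ratios of successive critical values for even orthogonal groups, with the character fixed, are treated in \cite{BR,CCDR}.

Our use of the doubling integral \cite{GPSR} follows Garrett \cite{Gar} and Shimura \cite{Sh00}. Algebraicity of critical standard $L$-values (type (A) below) is known in great generality; see \cite{Sh00,Liu,HPSS,HK}. We include a proof because we need arbitrary vector weights, exact Gauss sums, and the residue, all in one normalization. Holomorphic residues of this kind go back to Shimura \cite{Sh83}. The sections at the auxiliary prime are modeled on the $p$-adic constructions of \cite{BS,Liu}, and the differential operators are essentially Ibukiyama's \cite{Ibu}. The application of potential automorphy and Brauer induction to special values follows Harris \cite{Har09}.

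\section{Our setting}\label{sec:setting}
We fix notation for Galois equivariance (\S\ref{sec:conv}) and collect facts about $\GL_{2n}$ (\S\ref{sec:GL}). Let $F$ be a totally real field of degree $d$ and discriminant $D_F$, with adeles $\A$. Its real places are identified with its embeddings in $\C$. In Sections \ref{sec:setting}--\ref{sec:orth}, the letter $g$ denotes a group element.

\subsection{Equivariance and Gauss sums}\label{sec:conv}
Suppose $a(x)$ and $b(x)$ depend on data $x$ on which $\Aut(\C)$ acts. We write $a\sim b$ if $b(x^\sigma)\neq0$ and $\sigma(a(x)/b(x))=a(x^\sigma)/b(x^\sigma)$ for all $\sigma$.

Let $\psi$ be the character of $\A/F$ equal to $e(x)=e^{2\pp ix}$ at each real place. Define $t_\sigma\in\widehat\Z^\times$ by $\sigma(\psi(x))=\psi(t_\sigma x)$ for $x\in\A_f$.

A \emph{character of $F$} is a Hecke character of finite order. It has \emph{parity} $\epsilon\in\Z/2\Z$ if $\chi_v(-1)=(-1)^\epsilon$ for all real $v$. Let $\g(\chi)$ be the Gauss sum of the primitive Dirichlet character attached to $\chi|_{\A_\Q^\times}$. Then
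\begin{equation}\label{eq:gauss}
\sigma(\g(\chi))=\chi^\sigma(t_\sigma)\,\g(\chi^\sigma).
\end{equation}
Hence $\g(\chi\chi')\sim\g(\chi)\g(\chi')$. The character of $F(\sqrt\delta)$ has Gauss sum $\sim\sqrt{N_{F/\Q}\delta}$. The Siegel--Klingen theorem (see \cite[\S3]{Sh78}) says that if $m\ge1$ and $\chi$ has parity $m$, then
\begin{equation}\label{eq:SK}
L^S(m,\chi)\sim(2\pp i)^{dm}D_F^{1/2}\g(\chi).
\end{equation}

\subsection{Regular orthogonal representations}\label{sec:GL}
Let $I(l)$ be the representation of the Weil group of $\R$ induced from $z\mapsto(z/\bar z)^l$.

\begin{defi}
A cuspidal representation $\Pi$ of $\GL_{2n}(\A)$ is \emph{regular orthogonal} if it is self-dual and its parameter at each real place $v$ is $\bigoplus_iI(l_{v,i})$, for integers $l_{v,1}>\dots>l_{v,n}>0$. We put $|l|=\sum_{v,i}l_{v,i}$ and $l_{\min}=\min_vl_{v,n}$. We write $\omega$ for the central character.
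\end{defi}

Such a $\Pi$ is of orthogonal type, because its real parameters are not symplectic \cite[Theorem 1.4.2]{Art}. The character $\omega$ has parity $n$, and $\omega^2=1$. We write $L(s,\Pi\otimes\chi)$ for the Euler product over all finite places. It is entire, and nonzero for $\mathrm{Re}(s)\ge1$ by Jacquet--Shalika. We use three further facts.

First, $\Pi|\det|^{1/2}$ is regular algebraic. By \cite[Th\'eor\`eme 3.13, Lemme 4.6]{Clo} there is a regular orthogonal $\Pi^\sigma$, with weights $l_{v,i}$ at the place $\sigma v$, such that the Euler polynomials of $\Pi^\sigma\otimes\chi^\sigma$ are the conjugates of those of $\Pi\otimes\chi$. The corresponding field of rationality $\Q(\Pi)$ is a number field. It is totally real, since each $\Pi^\sigma$ is unitary and self-dual.

Second, $\Pi$ is tempered at all places. It has $\ell$-adic Galois representations with Hodge--Tate weights $\pm l_{v,i}$ which satisfy local-global compatibility \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}.

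Third, for $1\le m\le l_{\min}$ the functional equation reads
\begin{equation}\label{eq:FE}
L(1-m,\Pi\otimes\chi)=\gamma\cdot L(m,\Pi\otimes\chi^{-1}),\qquad 0\ne\gamma\sim(2\pp i)^{nd(1-2m)}\g(\omega\chi^{2n}).
\end{equation}
Indeed, each $I(l)$ contributes $i^{2l+1}\Gamma_\C(m+l)/\Gamma_\C(1-m+l)\in(2\pp i)^{1-2m}\Q^\times$. At an integer, the product of the finite $\varepsilon$-factors is $\sim$ the Gauss sum of the determinant \cite[\S5]{De79}.

\begin{lem}\label{lem:aux}
Let $\chi$ be a character of $F$. For all but finitely many quadratic characters $\eta$, there are infinitely many unramified places $v_0$ such that $\chi_{v_0}=\omega_{v_0}=1$, $\eta_{v_0}\neq1$, and no Satake parameter of $\Pi_{v_0}$ equals $\pm1$.
\end{lem}
\begin{proof}
Let $r$ be an $\ell$-adic representation attached to $\Pi$, and let $\mathcal G$ be the identity component of the Zariski closure of its image. A Hodge--Tate cocharacter takes values in $\mathcal G$ and has no weight $0$. So $\det(1-x^2)$ does not vanish identically on $\mathcal G$.

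Choose an open subgroup $\Gamma$ of the Galois group on which $\chi$ and $\omega$ are trivial and such that $r(\Gamma)\subset\mathcal G$. Only finitely many $\eta$ are trivial on $\Gamma$. For any other $\eta$, the coset $\{x\in\Gamma:\eta(x)=-1\}$ has Zariski dense image in $\mathcal G$. Hence $\det(1-r(x)^2)\ne0$ on a nonempty open subset of this coset. Chebotarev's theorem completes the proof.
\end{proof}

\section{\texorpdfstring{Modular forms on $\Sp_{2n}$}{Modular forms on Sp(2n)}}\label{sec:forms}
Section \ref{sec:HS} recalls the Galois action on Hilbert--Siegel modular forms. Section \ref{sec:descent} constructs the form whose norm is our period.

\subsection{Hilbert--Siegel modular forms}\label{sec:HS}
Let $G=\Sp_{2n}$ over $F$, with elements $g=\sm abcd$. For symplectic groups of any size, put $\mathbf n(x)=\sm1x01$, $\mathbf m(a)=\diag(a,{}^ta^{-1})$, and $J=\sm0{-1}10$.

Let $\kappa_{v,1}\ge\dots\ge\kappa_{v,n}\ge n+1$ be integers. Let $(\rho_\kappa,V_\kappa)$ be the tensor product over real $v$ of the representations of $\GL_n$ of highest weight $\kappa_v$. On each factor fix a $\Q$-structure, a rational positive definite symmetric bilinear form $(\,,\,)$ for which $\rho({}^ta)$ is adjoint to $\rho(a)$, and a rational highest weight vector of length $1$. Let $e_\kappa$ be the product of these vectors.

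Let $\cM_\kappa\supset\cS_\kappa$ be the spaces of $V_\kappa$-valued holomorphic modular forms and cusp forms of all levels. A form $f$ lifts to a function $\mathbf f$ on $G(F)\backslash G(\A)$, equal to $\rho_\kappa(ci+d)^{-1}f(gi)$ on $G(F_\infty)$. Thus $G(\A_f)$ acts on $\cM_\kappa$. Put $\varphi_f=(\mathbf f,e_\kappa)$.

\subsubsection{Galois action}
We use the following facts from \cite[\S\S9--10]{Sh00}. Applying $\sigma$ to Fourier coefficients, and moving the factor at $v$ to the place $\sigma v$, gives a bijection $f\mapsto f^\sigma$ from $\cM_\kappa$ to $\cM_{\kappa^\sigma}$. It preserves cusp forms and satisfies
\begin{equation}\label{eq:rec}
(gf)^\sigma=g^\sigma f^\sigma\quad(g\in G(\A_f)),\qquad \sm abcd^\sigma:=\sm a{t_\sigma b}{t_\sigma^{-1}c}d .
\end{equation}
Both $\cM_\kappa$ and $\cS_\kappa$ are spanned by forms with coefficients in number fields. Complex conjugation gives $f^\natural$, and $\varphi_{f^\natural}(g)=\overline{\varphi_f(g^\natural)}$ with $g^\natural=\sm a{-b}{-c}d$.

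\subsubsection{Petersson inner product}
Give $G(\mathcal O_v)$ volume $1$ for finite $v$. At real places use $\det(y)^{-n-1}dx\,dy$ and the probability measure on $U(n)$. Put
\[
\langle f,f'\rangle=\int_{G(F)\backslash G(\A)}\varphi_f\,\overline{\varphi_{f'}}\,dg,\qquad B(f,f')=\langle f,(f')^\natural\rangle .
\]
Up to a rational factor, $\langle\,,\,\rangle$ is the classical integral with no division by the volume, as in \cite{ERS}. The pairing $B$ is bilinear, and $B(gf,g^\natural f')=B(f,f')$.

\subsection{The form associated to a regular orthogonal representation}\label{sec:descent}
Let $\Pi$ be regular orthogonal, and put $\kappa_{v,i}=l_{v,i}+i$. Let $\cS_\Pi$ be the sum of the irreducible $G(\A_f)$-submodules $\tau\subset\cS_\kappa$ whose standard Satake parameters are almost everywhere those of $\Pi\boxplus\omega$. The Satake isomorphism for $G$ is defined over $\Q$, so \eqref{eq:rec} gives $\cS_\Pi^\sigma=\cS_{\Pi^\sigma}$.

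\begin{cond}\label{cond:sign}
Either $\omega\ne1$ or $4\mid nd$.
\end{cond}

\begin{lem}\label{lem:exist}
The module $\cS_\Pi$ is multiplicity free. Under Condition \ref{cond:sign}, it contains a nonzero form $f_\Pi$ fixed by $\Aut(\C/\Q(\Pi))$.
\end{lem}
\begin{proof}
The parameter $\Pi\boxplus\omega$ is generic. Its centralizer in $\SO_{2n+1}$ is generated by $z=\diag(-1_{2n},1)$. By \cite[Theorem 1.5.2]{Art}, a member of the global packet occurs discretely, with multiplicity one, exactly when the product of its local characters is $1$ on $z$.

At each real place take the holomorphic discrete series, which has weight $\kappa_v$. Its character takes alternating signs on the $n$ generators attached to the $I(l_{v,i})$ \cite[Chapter 9]{CR}. If $\omega=1$, then $n$ is even and the real places contribute $(-1)^{nd/2}=1$. We then take trivial characters at the finite places.

If $\omega\neq1$, choose a finite $v$ with $\omega_v\ne1$. The $(-1)$-eigenspace of $z$ has nontrivial determinant at $v$, so $z$ is nontrivial in the local component group. Hence the sign can be adjusted at $v$.

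The resulting representation is tempered at infinity, hence cuspidal by Wallach's theorem. So $\cS_\Pi\ne0$, and Galois descent provides $f_\Pi$.
\end{proof}

Since $\Q(\Pi)$ is totally real, $(f_\Pi^\sigma)^\natural=f_\Pi^\sigma$ for all $\sigma$.

\begin{lem}\label{lem:lambda}
Let $\tau\subset\cS_\Pi$ be irreducible. Then $\tau^\natural=\tau$, so $B$ is nondegenerate on $\tau$. For each $\sigma$ there is $\lambda\in\C^\times$ such that
\[
\sigma(B(f,f'))=\lambda\,B(f^\sigma,(f')^\sigma)\qquad(f\in\cM_\kappa,\ f'\in\tau).
\]
\end{lem}
\begin{proof}
Conjugation by an element of similitude $-1$ carries each irreducible representation of $G(F_v)$ to its contragredient \cite[Chapitre 4]{MVW}. So $\tau^\natural\cong\tau$, and equality follows from multiplicity one.

Consider constant terms along the parabolic with Levi $\GL_1\times\Sp_{2n-2}$. They embed $\cM_\kappa/\cS_\kappa$ in a representation induced from this parabolic. On the image of the Siegel operator, $\GL_1(\R)$ acts with weight $\kappa_{v,n}$ \cite{Wei}. So the quotient is zero unless $\kappa_{v,n}$ is independent of $v$. In that case every irreducible subquotient has, at almost every place $u$, a Satake parameter of absolute value $q_u^{\kappa_{v,n}-n}>1$. Since $\tau$ is tempered, it is not such a subquotient.

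Therefore $\mathrm{Hom}_{G(\A_f)}(\cM_\kappa,\tau)$ is a line. So every bilinear pairing on $\cM_\kappa\times\tau$ invariant under all $(g,g^\natural)$ is a multiple of $B$. By \eqref{eq:rec}, the pairing $\sigma^{-1}(B(f^\sigma,(f')^\sigma))$ is invariant. It is nonzero by the first assertion, applied to $\tau^\sigma$.
\end{proof}

The next two sections prove the following theorem.

\begin{thm}\label{thm:orth}
Let $\Pi$ be regular orthogonal and satisfy Condition \ref{cond:sign}. Let $\chi$ have parity $\epsilon$, and let $m$ be an integer with $1-l_{\min}\le m\le l_{\min}$. Then
\begin{equation}\label{eq:orth}
0\neq L(m,\Pi\otimes\chi)\sim(2\pp i)^{ndm}\,\pp^{|l|}\,D_F^{n/2}\,\g(\chi)^n\,\g(\omega)^{m+\epsilon+n+1}\,\langle f_\Pi,f_\Pi\rangle .
\end{equation}
\end{thm}

Euler polynomials are equivariant, so the relation $\sim$ also holds for the partial $L$-functions.

\section{\texorpdfstring{Eisenstein series on $\Sp_{4n}$}{Eisenstein series on Sp(4n)}}\label{sec:Eis}
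We define the series in \S\ref{sec:Edef}, compute their Fourier coefficients in \S\ref{sec:Fourier}, and restrict them to $G\times G$ in \S\ref{sec:restrict}.

\subsection{Definition of the Eisenstein series}\label{sec:Edef}
We consider triples $(m,k,\xi)$ of two types:
\begin{itemize}
\item[(A)] $1\le m\le l_{\min}$, $k=m+n$, and $\xi$ is a character of parity $k$;
\item[(B)] $m=1$, $k=n$, and $\xi=\omega$.
\end{itemize}
Let $S$ be a finite set of finite places containing those that divide $2D_F$ or at which $\xi$ or $\Pi$ ramifies. Let $\Phi=\otimes_{v\in S}\Phi_v$ be a Schwartz function on $\Sym_{2n}(F_S)$. Put $\widehat\Phi(T)=\int\Phi(x)\psi(-\tr Tx)\,dx$, where the integral matrices have volume $1$.

\begin{cond}\label{cond:Phi}
There is $v_0\in S$ such that $(-1)^n\det T$ is a nonzero square in $F_{v_0}$ whenever $\widehat\Phi_{v_0}(T)\ne0$. In type (A), moreover, $\xi_{v_0}\ne1$.
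\end{cond}

We assume this throughout the section. Put $\Phi^\sigma(x)=\sigma(\Phi(t_\sigma^{-1}x))$. Then $\widehat{\Phi^\sigma}=\sigma\circ\widehat\Phi$, so $(\xi^\sigma,\Phi^\sigma)$ also satisfies the condition.

Let $H=\Sp_{4n}$, with Siegel parabolic $P$. Write $c_h,d_h$ for the lower blocks of $h\in H$. Define $\Psi_s=\otimes_v\Psi_{v,s}$, satisfying $\Psi_s(\mathbf n(x)\mathbf m(a)h)=\xi(\det a)|\det a|^{s+n}\Psi_s(h)$, as follows.
\begin{itemize}
\item For finite $v\notin S$, it is the spherical section with $\Psi_{v,s}(1)=1$.
\item For $v\in S$, it is $\xi_v(\det c_h)^{-1}|\det c_h|^{-s-n}\Phi_v(c_h^{-1}d_h)$ if $\det c_h\neq0$, and $0$ otherwise.
\item For real $v$, it is $(\det\Lambda)^{-k}|\det\Lambda|^{k-s-n}$, where $\Lambda=\Lambda(h)=ic_h+d_h$.
\end{itemize}
Put $b^S(s)=L^S(s+n,\xi)\prod_{j=0}^{n-1}L^S(2s+2j,\xi^2)$ and
\[
E(h,s)=\frac{b^S(s)}{L^S(s,\xi\omega)}\sum_{\gamma\in P(F)\backslash H(F)}\Psi_s(\gamma h).
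\]

\subsection{Fourier expansions}\label{sec:Fourier}
Define
\[
C=D_F^{n/2}\,\pp^{nd(k+m)}\cdot\begin{cases}i^{nd}\g(\omega)&\text{in type (A)},\\1&\text{in type (B)}.\end{cases}
\]

\begin{prop}\label{prop:fourier}
The series $E(h,s)$ is regular at $s=m$. Its value there is the lift of a holomorphic modular form of weight $k$, with expansion
\[
C\sum_{T\gg0}a(T,\xi)\,\widehat\Phi(T)\,e(\tr TZ),\qquad \sigma(a(T,\xi))=a(T,\xi^\sigma).
\]
\end{prop}
\begin{proof}
By strong approximation it suffices to examine the Fourier coefficients on $H(F_\infty)$. There only the big Bruhat cell contributes. So the coefficient at $T$ is
\[
D_F^{-n(2n+1)/2}\prod_vW_{T,v},\qquad W_{T,v}=\int_{\Sym_{2n}(F_v)}\Psi_{v,s}(J\mathbf n(x)h_v)\,\psi_v(-\tr Tx)\,dx .
\]
The places in $S$ contribute $\widehat\Phi(T)$. Hence we may assume that $\det T\ne0$ and that the character $\chi_T$ of $F(\sqrt{(-1)^n\det T})$ is trivial at $v_0$.

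For finite $v\notin S$, the formula for the Siegel series \cite[\S16]{Sh00} gives
\[
W_{T,v}=b_v(s)^{-1}L_v(s,\xi\chi_T)\,P_{T,v}\big(\xi_v(\varpi_v)q_v^{-s}\big).
\]
Here $P_{T,v}\in\Q[X]$ is independent of $\xi$, equals $1$ for almost all $v$, and vanishes unless $T$ is integral at $v$. After normalization, the $L$-factors combine to
\[
R_T(s)=L^S(s,\xi\chi_T)/L^S(s,\xi\omega).
\]

At a real place take $h_v=\mathbf n(X)\mathbf m(Y^{1/2})$ and $Z=X+iY$. Put $\alpha=(s+n+k)/2$ and $\beta=(s+n-k)/2$. Then
\[
W_{T,v}=(\det Y)^{(s+n)/2}e(\tr TX)\int\det(x+iY)^{-\alpha}\det(x-iY)^{-\beta}e(-\tr Tx)\,dx .
\]
We use two results of \cite[\S\S3--4]{Sh82}. If $T$ is nonsingular with $j$ negative eigenvalues, the integral is $\Gamma_j(\beta)^{-1}$ times an entire function, where $\Gamma_j(\beta)=\pp^{j(j-1)/4}\prod_{i=0}^{j-1}\Gamma(\beta-i/2)$. If $T>0$, and either $\beta=0$ or $\alpha=n+\frac12$, the integral equals
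\[
i^{-2nk}\,2^{-n(2n-1)}(2\pp)^{2n\alpha}\,\Gamma_{2n}(\alpha)^{-1}(\det T)^{\alpha-n-1/2}\det(2Y)^{-\beta}e^{-2\pp\tr TY}.
\]
At $s=m$ we have $(\alpha,\beta)=(k,0)$ in type (A) and $(\alpha,\beta)=(n+\frac12,\frac12)$ in type (B). In both cases $\Gamma_{2n}(\alpha)\in\pp^{n^2}\Q^\times$. So for $T>0$ the value $W_{T,v}$ is a fixed rational multiple of
\[
\pp^{n(k+m)}(\det T)^{\alpha-n-1/2}(\det Y)^{k/2}e(\tr TZ).
\]

\emph{Type (A).} The character $\xi\chi_T$ is nontrivial at $v_0$, so $R_T$ is regular at $m$. Since $\Gamma_j(0)^{-1}=0$ for $j\ge1$, only totally positive $T$ survive. For those $T$, both $\xi\chi_T$ and $\xi\omega$ have parity $m$. By \eqref{eq:SK},
\[
N_{F/\Q}(\det T)^{m-1/2}R_T(m)\sim N_{F/\Q}(\det T)^{1/2}\,\g(\chi_T)/\g(\omega)\sim i^{nd}\g(\omega).
\]

\emph{Type (B).} The denominator of $R_T$ is $\zeta_F^S(s)$. So $R_T(1)=1$ if $\chi_T=\omega$, and $R_T(1)=0$ otherwise. If $\chi_T=\omega$, then $\det T$ is totally positive, so $j$ is even at each real place. Since $\Gamma_j(\frac12)^{-1}=0$ for $j\ge2$, again only totally positive $T$ survive. The power of $\det T$ is trivial in this case, and the proposition follows.
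\end{proof}

\subsection{\texorpdfstring{Differential operators and restriction to $G\times G$}{Differential operators and restriction}}\label{sec:restrict}
Let $\iota:G\times G\to H$ be the embedding that induces $(z_1,z_2)\mapsto\diag(z_1,z_2)$. At a real place, the matrix $W(h)=\Lambda^{-1}\overline\Lambda$ is symmetric. Let $W_{12}$ be its upper right $n\times n$ block. Since $k\le\kappa_{v,n}$, the representation $\rho_{\kappa_v}\otimes\det^{-k}$ is polynomial, of degree $r_v=\sum_i(\kappa_{v,i}-k)$. Put $r=\sum_vr_v$ and
\[
\Psi^\kappa_s=\Psi_s\cdot\bigotimes_{v\mid\infty}(\rho_{\kappa_v}\otimes{\det}^{-k})(W_{12}(h_v)).
\]
This section takes values in $\mathrm{End}(V_\kappa)=V_\kappa\otimes V_\kappa$. Right translation by $(u_1,u_2)\in U(n)\times U(n)$ replaces $W_{12}$ by $u_1^{-1}W_{12}\,{}^tu_2^{-1}$. So it multiplies $\Psi_s^\kappa$ by $\rho_\kappa(u_1)^{-1}\otimes\rho_\kappa(u_2)^{-1}$. Define $E^\kappa(h,s)$ like $E(h,s)$, using $\Psi_s^\kappa$.

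\begin{prop}\label{prop:kernel}
The series $E^\kappa(h,s)$ is regular at $s=m$. There are elements $\cK_\kappa(\xi,\Phi)\in\cM_\kappa\otimes\cM_\kappa$ such that
\[
\cK_\kappa(\xi,\Phi)^\sigma=\cK_{\kappa^\sigma}(\xi^\sigma,\Phi^\sigma),
\]
and such that $E^\kappa(\iota(\cdot,\cdot),m)-C\pp^r\cK_\kappa(\xi,\Phi)$ is orthogonal to $\varphi_f\otimes\varphi_{f'}$ for all $f,f'\in\cS_\kappa$.
\end{prop}
\begin{proof}
We construct operators at one real place and take their tensor product at the end. For a complex symmetric matrix $U$, let $\mathbf e(U)\in H(\C)$ fix the block column $\binom{-i}1$ and send $\binom i1$ to $\binom i1+\binom{-i}1U$. These elements form the group $\exp\p^+$. The conjugate algebra $\p^-$ kills lifts of holomorphic functions. We give the complexified Lie algebra the $\Q$-structure defined by the basis of columns of $\binom{\pm i}1$. For small $U$,
\[
\Psi_{v,s}(h\,\mathbf e(U))=\Psi_{v,s}(h)\det(1+W(h)U)^{-\alpha}.
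\]
By \cite[Theorem 3.8]{FK}, $\det(1-W\overline U)^{-\alpha}$ is the sum of the reproducing kernels of the irreducible $\GL_{2n}$-summands of the polynomial ring, with coefficients
\[
\prod_{j=1}^{2n}\prod_{i=0}^{\mu_j-1}\Big(\alpha-\frac{j-1}2+i\Big),\qquad \mu_1\ge\dots\ge\mu_{2n}\ge0 .
\]
These are positive for $\alpha>n-\frac12$, which holds at $s=m$. So there is a unique $X(s)\in\Sym^{r_v}(\p^+)\otimes V_{\kappa_v}\otimes V_{\kappa_v}$ with $X(s)\Psi_{v,s}=\Psi^\kappa_{v,s}$. It has coefficients in $\Q(s)$ and is regular at $m$. Thus $E^\kappa=X(s)E$ is regular at $m$.

Let $M\cong\Sym(\p^+)$ be the generalized Verma module of scalar lowest weight $k$. As $k>n-\frac12$, the same expansion shows that its invariant Hermitian form is positive definite. Let $\p_0^\pm\subset\p^\pm$ be the block diagonal parts, which come from $G\times G$. Then
\[
M=\ker(\p_0^-)\oplus\p_0^+M .
\]
This decomposition is graded, rational, and stable under $U(n)\times U(n)$. Write $X(m)=X^0+X'$ accordingly.

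Let $E$ denote the holomorphic form $E(\cdot,m)$. The function $X'E\circ\iota$ is a sum of $\p_0^+$-derivatives. By integration by parts, it is orthogonal to holomorphic cusp forms. The function $X^0E\circ\iota$ is killed by $\p_0^-$ and has weight $\kappa$ in each variable. So it is the lift of an element of $\cM_\kappa\otimes\cM_\kappa$.

It remains to compute the Fourier coefficients of this element. Let $\theta_T$ be the weight $k$ lift of $e(\tr TZ)$. For a scalar $y>0$ and $h=\mathbf m(y^{1/2})$,
\[
\theta_T(h\,\mathbf e(U))=y^{nk}e^{-2\pp y\tr T}\det(1+U)^{-k}\exp\big(4\pp y\tr TU(1+U)^{-1}\big).
\]
So $X^0\theta_T(h)=y^{nk}e^{-2\pp y\tr T}Q_v(\pp yT)$, where $Q_v$ is a polynomial with rational coefficients depending only on $\kappa_v,k,m$. On the other hand, $X^0\theta_T\circ\iota$ is holomorphic of weight $\kappa_v$ in each variable. It is therefore the lift of a constant vector $c$ times $e(\tr T_1z_1+\tr T_2z_2)$, where $T_1,T_2$ are the diagonal blocks of $T$. Comparing the two gives $Q_v(\pp yT)=y^{r_v}c$ for all $y$. Hence $c=\pp^{r_v}Q_v(T)$.

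Thus $X^0E\circ\iota$ is the lift of $C\pp^r\cK_\kappa(\xi,\Phi)$, where the coefficient of $\cK_\kappa(\xi,\Phi)$ at $(T_1,T_2)$ is
\[
\sum_Ta(T,\xi)\,\widehat\Phi(T)\bigotimes_{v\mid\infty}Q_v(v(T)).
\]
The sum runs over the totally positive $T$ in a lattice that have diagonal blocks $T_1,T_2$, so it is finite. Its equivariance follows from Proposition \ref{prop:fourier}.
\end{proof}

\section{Algebraicity for regular orthogonal representations}\label{sec:orth}
We evaluate the doubling integral in \S\ref{sec:integral} and prove Theorem \ref{thm:orth} in \S\ref{sec:prooforth}.

\subsection{Integral representation}\label{sec:integral}
Let $\tau\subset\cS_\Pi$ be irreducible. Let $f_1,f_2\in\tau$ be fixed by $G(\mathcal O_v)$ for $v\notin S$. Choose $\delta\in\Sp_{4n}(\Z)$ with $c_\delta=\sm1100$ and $d_\delta=\sm001{-1}$. The stabilizer of $P\delta$ in $G\times G$ is $\{(g,g^\natural)\}$. For $h=\delta\iota(g,1)$ we have
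\begin{equation}\label{eq:blocks}
c_h=\sm a1c0,\qquad d_h=\sm b0d{-1}.
\end{equation}

Put $A(g)=\frac12(a+d+i(c-b))$ at real places. The normalized matrix coefficient of $\varphi_f$ at infinity is $\Theta(g)=(\rho_\kappa(A(g))^{-1}e_\kappa,e_\kappa)$. Write $E^\circ$ and $\Psi^\circ$ for the components of $E^\kappa$ and $\Psi^\kappa$ along $e_\kappa\otimes e_\kappa$. Define
\[
z(s)=\int_{G(F_\infty)}\Psi^\circ_{\infty,s}(\delta\iota(g^\natural,1))\,\Theta(g)\,dg,\qquad
Z_s(\xi,\Phi)f=\int_{G(F_S)}\Psi_{S,s}(\delta\iota(g^\natural,1))\,gf\,dg .
\]
By \cite[Part A]{GPSR} and \cite{LR}, the doubling integral unfolds to the orbit of $\delta$, and its unramified factors are $L_v(s,(\Pi\boxplus\omega)\otimes\xi)/b_v(s)$. With our normalization of $E$, this gives
\begin{equation}\label{eq:doubling}
\iint E^\circ(\iota(g_1,g_2),s)\,\varphi_{f_1}(g_1^\natural)\,\varphi_{f_2}(g_2^\natural)\,dg_1dg_2
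=z(s)\,L^S(s,\Pi\otimes\xi)\,B(Z_s(\xi,\Phi)f_1,f_2).
\end{equation}

\subsubsection{Infinite part}
\begin{lem}\label{lem:arch}
The integral $z(s)$ converges for $\mathrm{Re}(s)>m-1$, and
\[
z(m)\in i^{ndk}\,\pp^{dn(n+1)/2}\,\Q^\times .
\]
This value is unchanged if $\kappa$ is replaced by $\kappa^\sigma$.
\end{lem}
\begin{proof}
We work at one real place and use \eqref{eq:blocks}. Subtract $i$ times the first block row from the second. The second row of $\Lambda$ becomes $(2A(g),0)$, and that of $\overline\Lambda$ becomes $(*,-2)$. Hence $\det\Lambda=(-2i)^n\det A(g)$ and $W_{12}=-A(g)^{-1}$. Since $A(g^\natural)=\overline{A(g)}$, the local factor of $z(s)$ is
\[
\pm(2i)^{-nk}\,2^{n(k-s-n)}\int|\Theta(g)|^2\,|\det A(g)|^{k-s-n}\,dg .
\]
By the Cartan decomposition, $A(g)=u_1\diag(x_j^{-1/2})u_2$ with $u_i\in U(n)$ and $0<x_1\le\dots\le x_n\le1$. The radial measure is $\gamma_n\prod_jx_j^{-n-1}\prod_{i<j}(x_j-x_i)\,dx$. Here $\gamma_n\in\pp^{n(n+1)/2}\Q^\times$, by Hua's formula for the Euclidean volume of the bounded domain \cite[Chapter II]{Hua}. By Schur orthogonality the last integral equals
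\[
\frac{\gamma_n}{(\dim V_{\kappa_v})^2}\int\tr\rho_{\kappa_v}(\diag(x))\prod_jx_j^{-n-1+(s+n-k)/2}\prod_{i<j}(x_j-x_i)\,dx .
\]
We have $\kappa_{v,n}\ge n+1$ and $m+n-k\in\{0,1\}$, which gives convergence. At $s=m$ the integrand is positive. It is a rational combination of monomials with exponents in $\frac12\Z_{\ge0}$, and each of these has a rational integral over the simplex.
\end{proof}

\subsubsection{Finite part}
Call a finite place $v_0$ \emph{good} for $(\Pi,m,k,\xi)$ if
\begin{itemize}
\item $\Pi$ and $\xi$ are unramified at $v_0$, and $\omega_{v_0}=1$;
\item no Satake parameter of $\Pi_{v_0}\otimes\xi_{v_0}$ equals $1$;
\item in type (A), $\xi_{v_0}\ne1$.
\end{itemize}

\begin{lem}\label{lem:finite}
Suppose $v_0\in S$ is good and $\tau$ is unramified at $v_0$ and outside $S$. Then $f_1$ and $\Phi$ can be chosen so that Condition \ref{cond:Phi} holds and $Z_s(\xi,\Phi)f_1$ is regular and nonzero at $s=m$. Moreover,
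\begin{equation}\label{eq:Zsigma}
Z_m(\xi^\sigma,\Phi^\sigma)f_1^\sigma=\xi^\sigma(t_\sigma)^n\,\big(Z_m(\xi,\Phi)f_1\big)^\sigma .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:blocks}, the kernel of $Z_s$ is supported on $\det c\neq0$, where it equals
\begin{equation}\label{eq:ker}
\xi(\det c)^{-1}|\det c|^{-s-n}\,\Phi\begin{pmatrix}-c^{-1}d&c^{-1}\\{}^tc^{-1}&-ac^{-1}\end{pmatrix}.
\end{equation}
We take $f_1$ to be a pure tensor. For $v\in S\setminus\{v_0\}$, let $\Phi_v$ be the characteristic function of a small neighborhood of $\sm0110$. The local operator then acts on $f_1$ as a positive multiple of $J$.

At $v_0$, let $q$ be the size of the residue field. Embed $\tau_{v_0}$ in the normalized induction, from the Siegel parabolic, of an unramified tempered representation $\varsigma$ of $\GL_n$. Since $\omega_{v_0}=1$, we have $\Pi_{v_0}=\varsigma\boxplus\varsigma^\vee$. Choose the component $\varphi$ of $f_1$ at $v_0$ so that $\varphi(J)\ne0$. Take
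\[
\Phi_{v_0}\sm{x_1}{x_0}{{}^tx_0}{x_2}=\Phi_1(x_1)\Phi_0(x_0)\Phi_2(x_2),
\]
with the factors chosen in the following order.
\begin{enumerate}
\item $\Phi_1$ is the characteristic function of a lattice so small that $u=\int\Phi_1(y)\varphi(J\mathbf n(y))\,dy$ is nonzero.
\item $\widehat\Phi_0$ is the characteristic function of an open subgroup of $\GL_n(\mathcal O_{v_0})$ that fixes $u$.
\item $\widehat\Phi_2$ is the characteristic function of a lattice so small that Condition \ref{cond:Phi} holds.
\end{enumerate}
The last choice is possible by compactness, since $(-1)^n\det\sm{T_1}{T_0}{{}^tT_0}0=(\det T_0)^2$ and the nonzero squares form an open set.

Write $g=\mathbf n(x)\mathbf m(e)J\mathbf n(y)$, so that $e={}^tc^{-1}$, $x=ac^{-1}$, and $y=c^{-1}d$. Haar measure is proportional to $|\det e|^{-n-1}dx\,d^\times e\,dy$. By \eqref{eq:ker}, the value of $Z_s\varphi$ at the identity is a nonzero constant times
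\[
\widehat\Phi_2(0)\int_{\GL_n(F_{v_0})}\Phi_0({}^te)\,\xi(\det e)\,|\det e|^{s+(n-1)/2}\,\varsigma(e)u\,d^\times e .
\]
This is a Godement--Jacquet integral. By the local functional equation \cite[Theorem 3.3]{GJ} and the choice of $\widehat\Phi_0$, it is a nowhere vanishing multiple of
\[
\prod_{j=1}^n\frac{1-\beta_j^{-1}q^{s-1}}{1-\beta_jq^{-s}}\cdot u ,
\]
where the $\beta_j$ are the Satake parameters of $\varsigma\otimes\xi_{v_0}$. They satisfy $|\beta_j|=1$ and $\beta_j\ne1$. So the value at $s=m$ is nonzero.

The vector $Z_sf_1$ lies in a fixed finite-dimensional space and is a rational function of $q^{-s}$ \cite{LR}. It is regular for $\mathrm{Re}(s)>0$ because $\tau_{v_0}$ is tempered \cite[Lemma 9.5]{GI}. The same holds for the conjugate data.

On each set $|\det c|_{v_0}=q^j$, the kernel \eqref{eq:ker} is locally constant with compact support. So each Laurent coefficient of $Z_sf_1$ is a finite sum. Replacing $g$ by $g^\sigma$ multiplies the argument of $\Phi$ by $t_\sigma$ and $\det c$ by $t_\sigma^{-n}$. By \eqref{eq:rec}, the identity \eqref{eq:Zsigma} therefore holds for each Laurent coefficient. Hence it holds for the rational functions, and for their values at the rational number $q^{-m}$.
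\end{proof}

\subsection{Proof of algebraicity}\label{sec:prooforth}

\begin{prop}\label{prop:good}
Assume Condition \ref{cond:sign}. If $(m,k,\xi)$ is of type (A) or (B) and has infinitely many good places, then \eqref{eq:orth} holds for $m$ and $\chi=\xi$.
\end{prop}
\begin{proof}
Write $f_\Pi=\sum_\tau f_\tau$, a finite sum over distinct irreducible $\tau\subset\cS_\Pi$. Choose $v_0$ and $S$ so that Lemma \ref{lem:finite} applies to all these $\tau$. Put
\[
\cL=z(m)\,L^S(m,\Pi\otimes\xi)/(C\pp^r)\neq0,
\]
and let $\cL'$ be the same quantity for $\Pi^\sigma$ and $\xi^\sigma$.

Fix $\tau$. Take $f_1$ and $\Phi$ from Lemma \ref{lem:finite}, put $f_3=Z_m(\xi,\Phi)f_1$, and choose $f_2$ with $B(f_3,f_2)\ne0$. Write $\cK=\cK_\kappa(\xi,\Phi)$. Apply \eqref{eq:doubling} and Proposition \ref{prop:kernel} to the original data and to their conjugates. With \eqref{eq:Zsigma}, this gives
\begin{align*}
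(B\otimes B)(\cK,f_1\otimes f_2)&=\cL\,B(f_3,f_2),\\
(B\otimes B)(\cK^\sigma,f_1^\sigma\otimes f_2^\sigma)&=\cL'\,\xi^\sigma(t_\sigma)^n\,B(f_3^\sigma,f_2^\sigma).
\end{align*}
Apply $\sigma$ to the first line. Lemma \ref{lem:lambda} produces a factor $\lambda^2$ on the left and $\lambda$ on the right. Hence $\sigma(\cL)=\lambda\,\xi^\sigma(t_\sigma)^n\cL'$.

In particular, $\lambda$ is independent of $\tau$. Distinct $\tau$ are orthogonal for $B$, so $\sigma\langle f_\Pi,f_\Pi\rangle=\lambda\langle f_\Pi^\sigma,f_\Pi^\sigma\rangle$. By \eqref{eq:gauss}, we obtain $\cL\sim\g(\xi)^n\langle f_\Pi,f_\Pi\rangle$.

Finally, $r=|l|+dn(n+1)/2-ndk$. In both types, Lemma \ref{lem:arch} and the definition of $C$ give
\[
C\pp^r/z(m)\sim(2\pp i)^{ndm}\,\pp^{|l|}\,D_F^{n/2}\,\g(\omega)^{m+k+n+1}.
\]
The character $\xi$ has parity $k$. The Euler factors at $S$ are finite, nonzero, and equivariant at $m\ge1$. This proves \eqref{eq:orth}.
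\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}]
By \eqref{eq:FE} we may assume $m\ge1$. Let $\mathcal A(m,\chi)$ be $L(m,\Pi\otimes\chi)$ divided by all factors on the right of \eqref{eq:orth} other than $\langle f_\Pi,f_\Pi\rangle$. It is nonzero.

Let $\eta$ be a quadratic character of parity $m+\epsilon+n$. Then $\Pi\otimes\eta$ is regular orthogonal, with the same weights and the same $\omega$. The triple $(m,m+n,\chi\eta)$ is of type (A). For all but finitely many $\eta$, Lemma \ref{lem:aux} gives infinitely many places that are good for $\Pi\otimes\eta$ and this triple. By Proposition \ref{prop:good},
\[
\mathcal A(m,\chi)\sim\g(\eta)^n\,\g(\omega)^{m+\epsilon+n}\,\langle f_{\Pi\otimes\eta},f_{\Pi\otimes\eta}\rangle .
\]
If two pairs $(m,\chi)$ have the same value of $m+\epsilon$ modulo $2$, one $\eta$ serves for both. So it suffices to prove $\mathcal A(m,\chi)\sim\langle f_\Pi,f_\Pi\rangle$ for one pair in each of the two classes.

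For $m+\epsilon\equiv n$, take $m=1$ and a quadratic $\chi=\eta$ of parity $n+1$ to which Lemma \ref{lem:aux} applies for the trivial character. This is of type (A) for $\Pi$ itself. For $m+\epsilon\equiv n+1$, take $m=1$ and $\chi=\omega$, which is of type (B). In both cases the places given by Lemma \ref{lem:aux} are good, so Proposition \ref{prop:good} applies.
\end{proof}

\section{\texorpdfstring{Proofs of the main theorems about Spin $L$-functions}{Proofs of the main theorems about Spin L-functions}}\label{sec:spin}
Section \ref{sec:lift} factors the Spin $L$-function in genus $3$. Section \ref{sec:proofmain} proves Theorem \ref{thm:main}, and Section \ref{sec:proofgenus} proves Theorem \ref{thm:genus}. In the first two of these, $F=\Q$, $g=3$, and $m_0\ge1$. The eight Spin weights are then distinct nonzero integers.

\subsection{\texorpdfstring{The Spin lift in genus $3$}{The Spin lift in genus 3}}\label{sec:lift}
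Let $\St(\pi)=\boxplus_i\mu_i[d_i]$ be the Arthur parameter of a constituent of $\pi|_{\Sp_6}$. Here $\mu[d]=\boxplus_{j=1}^d\mu|\cdot|^{(d+1)/2-j}$. The parameter is \emph{generic} if all $d_i=1$. We identify an elliptic newform with its unitary automorphic representation.

\subsubsection{Generic parameters}
The next lemma is due to Chenevier and Gan. We recall the construction to exhibit the local properties we use.

\begin{lem}[Section 3 of \cite{CG}]\label{lem:CG}
If $\St(\pi)$ is generic, there is an isobaric sum $\boxplus_j\Pi_j$ of regular orthogonal representations whose infinitesimal character consists of the Spin weights of $\pi$. Its Satake parameter is the Spin parameter of $\pi_p$ whenever $\pi_p$ is unramified.
\end{lem}
\begin{proof}
By \cite{Xu}, the global packet of $\pi$ contains a globally generic cuspidal representation. It has the same infinitesimal character and the same unramified components as $\pi$. Its theta lift to split $\mathrm{PGSO}_8$ is nonzero and globally generic. This lift is cuspidal. Otherwise $\St(\pi)$ would contain the trivial character, whereas its real component is $\bigoplus_iI(k_i-i)\oplus\mathrm{sgn}$.

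The theta lift transfers Satake parameters and infinitesimal characters through $\Spin_7\subset\Spin_8$. Apply triality and pull back to $\SO_8$. On dual groups, the composite is the Spin representation. The transfer of the result to $\GL_8$ is locally compatible and is an isobaric sum of self-dual cuspidal representations \cite{CKPSS}. Each summand has an infinitesimal character consisting of distinct nonzero integers. By Clozel's purity lemma \cite[Lemme 4.9]{Clo}, it is regular orthogonal.
\end{proof}

\subsubsection{Nongeneric parameters}
In level $1$, Chenevier and Gan handle these parameters by means of Galois representations. For general level we first construct a Galois representation by $\ell$-adic interpolation.

\begin{lem}\label{lem:CAP}
If $\St(\pi)$ is not generic, then at every unramified prime the Spin parameter of $\pi$ is the Satake parameter of one of the following.
\begin{itemize}
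\item[(I)] $(h\boxtimes\mu)\boxplus h[2]$, where $h$ and $\mu$ are elliptic newforms with trivial character.
\item[(II)] $h'\boxplus h[3]$, where $h$ and $h'$ are regular orthogonal on $\GL_2$, with the same central character and with real parameters $I(b/2)$ and $I(3b/2)$. Here $b=k_2-2$.
\end{itemize}
The infinitesimal character of this representation consists of the Spin weights.
\end{lem}
\begin{proof}
\emph{Step 1: the lift up to scalars.} The real packet of $\St(\pi)$ is an Adams--Johnson packet \cite{AMR}. If some $\mu_i$ were a character with $d_i>1$, its members would be cohomologically induced from characters of Levi subgroups with a factor $\Sp_{d_i-1}(\R)$. None of them would be a discrete series. So only two shapes are possible.

In case (I), $\St(\pi)=\mu[2]\boxplus\Ad(h)$ for newforms $\mu$ and $h$, where $\mu$ has trivial character. Their weights add up to $k_1+k_2+k_3-4$, so both are even. Put $\Pi_0=(h\boxtimes\mu)\boxplus h[2]$.

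In case (II), $\St(\pi)=\mu[3]\boxplus\eta_K$. Here $K$ is imaginary quadratic with character $\eta_K$, and $\mu=\Ind_K(\theta/\theta^c)$ for a Hecke character $\theta$ of infinity type $(z/|z|)^b$. We have $3b=k_1+k_2+k_3-6$, so $b$ is even. Put $h=\Ind_K\theta$, $h'=\Ind_K(\theta^2/\theta^c)$, and $\Pi_0=h'\boxplus h[3]$. Note that $h\boxtimes\mu=h'\boxplus h$.

In both cases two of the $k_i$ are equal, and $\Pi_0$ has the stated infinitesimal character. It therefore has an $\ell$-adic representation $r_0$, built from those of the newforms.

If the standard parameters at $p$ are $1,x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}$, then the Spin parameters are proportional to the products $\prod_{i\in J}x_i$, for $J\subset\{1,2,3\}$. Substituting the parameters of $\St(\pi)$ shows that, for almost all $p$, the Spin parameter of $\pi_p$ is a scalar $\zeta_p$ times that of $\Pi_{0,p}$. Taking determinants gives an $N\ge1$ with $\zeta_p^N=1$ for all these $p$.

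\emph{Step 2: a Galois representation.} Choose a principal level $M\ge3$ for $\pi$, an odd prime $\ell\nmid M$, and an Iwahori eigenvector at $\ell$. It has finite slope. By \cite[Theorem 1.1]{AIP}, it lies in an equidimensional family of cuspidal eigensystems which is finite over a three-dimensional affinoid of weights. A point of integral weight $k'$ is classical when $k_1'-k_2'$, $k_2'-k_3'$, and $k_3'$ are large.

Take a reduced irreducible component through $\pi$. The nebentypus takes finitely many values, so it is constant on the component, hence trivial. The classical points with $k_1'>k_2'>k_3'\ge4$ and $k_1'+4\ne k_2'+k_3'$ are Zariski dense. By Step 1 they have generic parameters. By Lemma \ref{lem:CG} they carry $8$-dimensional Galois representations, unramified outside $M\ell$, whose Frobenius polynomials are the Spin Hecke polynomials.

By \cite[Proposition 7.1.1]{Che}, the traces interpolate to a continuous pseudocharacter on the component. Specialize at $\pi$ and take a Tate twist. We obtain a semisimple representation $r$, unramified outside $M\ell$, whose Frobenius eigenvalues are the Spin parameters of $\pi_p$ for all $p\nmid M\ell$.

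\emph{Step 3: comparison.} By Chebotarev's theorem, $\tr r(x^N)=\tr r_0(x^N)$ for all $x$. The $N$th powers in a compact $\ell$-adic Lie group contain an open subgroup. So $r$ and $r_0$ are isomorphic on an open normal subgroup. It follows that $r$, like $r_0$, is the direct sum of its pure parts.

Let $r'$ and $r_0'$ be the parts of highest weight. They have dimension $2$, and $r_0'$ is attached to a twist of $h$. Their Frobenius eigenvalues differ by the factor $\zeta_p$, so $\Ad r'\cong\Ad r_0'$. Hence $r'\cong r_0'\otimes\nu$ for a character $\nu$. Comparing determinants shows that $\nu$ has finite order.

Replace $h$ by $h\otimes\nu$, and $h'$ by $h'\otimes\nu$. The Satake parameter of $h_p$ is now stable under multiplication by $\zeta_p$. In both cases $\Pi_0$ is the product of $h$ with a virtual representation. So the parameter of $\Pi_{0,p}$ is also stable under $\zeta_p$, and $r\cong r_0$. Varying $M$ and $\ell$ gives the assertion at every unramified prime.

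Finally, $r$ is self-dual with trivial determinant. So $h$ is self-dual, as is $h'$ in case (II). A self-dual newform of even weight has trivial character, which settles case (I). In case (II), the determinant shows that the two central characters agree.
\end{proof}

\subsection{\texorpdfstring{Proof of algebraicity in genus $3$}{Proof of algebraicity in genus 3}}\label{sec:proofmain}
The factors not covered by Theorem \ref{thm:orth} are Rankin--Selberg products.

\begin{lem}[Shimura]\label{lem:RS}
Let $h_1$ be a normalized newform of weight $k$. Let $h_2$ be a newform of weight $k'$ with $2\le k'<k$, or let $h_2=1[2]$ and $k'=2<k$. Assume that the product of their characters is trivial. For integers $m$ with $1-\frac{k-k'}2\le m\le\frac{k-k'}2$,
\[
L^S(m,h_1\times h_2\otimes\chi)\sim\pp^{2m+k-1}\,\g(\chi)^2\,\langle h_1,h_1\rangle .
\]
\end{lem}
\begin{proof}
Suppose $m\ge1$. The Euler factors are finite, nonzero, and equivariant, so we may enlarge $S$. Let $a_j$ and $b_j$ be the Fourier coefficients of $h_1$ and $h_2$, where $b_j$ is the sum of the divisors of $j$ if $h_2=1[2]$. The series $\sum_{(j,S)=1}\chi(j)b_jq^j$ is a holomorphic modular form of weight $k'$. With our normalization of the Petersson product, \cite[Theorem 3]{Sh76} says that the value of $\sum_{(j,S)=1}\chi(j)a_jb_jj^{-s}$ at $s=m+(k+k'-2)/2$ is $\sim\pp^{k-1}\langle h_1,h_1\rangle$. Multiplying by $L^S(2m,\chi^2)\sim\pp^{2m}\g(\chi)^2$ gives the claim.

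For $m\le0$, use the functional equation. The computation in \eqref{eq:FE} applies with $n=2$ and $\omega=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Spin Euler polynomials of $\pi^\sigma$ are the conjugates of those of $\pi$. So the factorizations of \S\ref{sec:lift} are compatible with $\sigma$.

Suppose first that $\St(\pi)$ is generic. Let $\Pi_j$ be as in Lemma \ref{lem:CG}, on $\GL_{2n_j}$ and with central character $\omega_j$. Then $\sum n_j=4$ and $\prod\omega_j=1$. If $n_j$ is odd, then $\omega_j\ne1$. So Condition \ref{cond:sign} holds unless $n_j=2$ and $\omega_j=1$. When it holds, we take $f_j=f_{\Pi_j}$.

In the remaining case, $\Pi_j$ descends to split $\SO_4$. So $\Pi_j=h_1\boxtimes h_2$ for newforms whose characters have trivial product. If the real parameter of $\Pi_j$ is $I(l)\oplus I(l')$ with $l>l'$, their weights are $l+l'+1$ and $l-l'+1$. Lemma \ref{lem:RS} then gives the relation in \eqref{eq:orth}, with $f_j=h_1$.

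Multiplying over $j$ and using $\prod\omega_j=1$, we get
\[
L^S(m,\pi\otimes\chi,\Spin)\sim\pp^{4m+w}\,\g(\chi)^4\prod_j\g(\omega_j)^{n_j}\prod_j\langle f_j,f_j\rangle .
\]
The character $\prod\omega_j^{n_j}$ is even and of order at most $2$. So $\prod\g(\omega_j)^{n_j}\in\sqrt D\,\Q^\times$ for a positive integer $D$. This proves \eqref{eq:main}. If the lift $\Pi$ is cuspidal, then $n=4$, $\omega=1$, and $\Q(\Pi)\subset\Q(\pi)$. This gives the last assertion, with $f=f_\Pi$.

In case (I) of Lemma \ref{lem:CAP}, apply Lemma \ref{lem:RS} to $h\times\mu$ and to $h\times1[2]$. In each product, $(k-k')/2$ is the smaller of its two positive Spin weights and $k-1$ is their sum. So \eqref{eq:main} holds with $\Omega=\langle h,h\rangle\langle h_1,h_1\rangle$, where $h_1$ is whichever of $h$ and $\mu$ has the larger weight.

In case (II), $m_0=b/2-1$ and $w=3b$. The value in question is
\[
L^S(m,h'\otimes\chi)\,L^S(m-1,h\otimes\chi)\,L^S(m,h\otimes\chi)\,L^S(m+1,h\otimes\chi).
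\]
Theorem \ref{thm:orth} applies to each factor, and the total exponent of $\g(\omega)$ is even. So \eqref{eq:main} holds with $\Omega=\langle f_{h'},f_{h'}\rangle\langle f_h,f_h\rangle^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ERS}]
Let $S$ be the set of primes dividing the level. The case $s_0=4$, $\chi=1$ of \cite[Theorem 1.1.2]{ERS} states that $L^S(4,\pi,\Spin)\sim\pp^{16+w}\langle\phi^\natural,\phi\rangle$. This value is nonzero, since by \S\ref{sec:lift} the Euler product converges absolutely for $\mathrm{Re}(s)>2$. Comparison with Theorem \ref{thm:main} gives $\Omega\sim\langle\phi^\natural,\phi\rangle$.
\end{proof}

\subsection{Proof of algebraicity in every genus}\label{sec:proofgenus}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Twist $\pi$ by the power $g(g+1)/4$ of the absolute value of the similitude. By \cite[Theorem A]{KS}, this twist has $\mathrm{GSpin}_{2g+1}$-valued Galois representations. Their composites $r$ with $\Spin$ form a regular, totally odd, polarized, weakly compatible system. Outside $S$ its Euler factors are the Spin factors of the twist.

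By the same theorem, the Zariski closure of the image in $\SO_{2g+1}$ is the whole group, a principal $\mathrm{PGL}_2$, or $G_2$ (when $g=3$). For $g\ge3$, the last two have a repeated weight in the Spin representation. This contradicts regularity. So $r$ is irreducible on every open subgroup.

Let $F_1/F$ be any finite totally real Galois extension. By \cite[Theorem 5.4.1]{BLGGT}, $r$ becomes automorphic over a totally real field $F'\supset F_1$ which is Galois over $F$. By solvable descent \cite[Lemma 2.2.2]{BLGGT}, it is automorphic over each intermediate field $E$ with $F'/E$ solvable. Undoing the twist, we obtain a self-dual cuspidal representation $\Pi_E$ of $\GL_{2n}(\A_E)$. It has trivial central character, its infinitesimal characters are the Spin weights, and $\Q(\Pi_E)\subset\Q(\pi)$.

Suppose $g\equiv0,3\pmod4$. The Spin weights are integers, so $\Pi_E$ is regular orthogonal. Since $4\mid n$, Theorem \ref{thm:orth} applies. For every character $\chi$ of $E$ that has a parity, it gives
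\begin{equation}\label{eq:E}
0\ne L(m,\Pi_E\otimes\chi)\sim\pp^{(ndm+w)[E:F]}\,\g(\chi)^n\,\langle f_{\Pi_E},f_{\Pi_E}\rangle .
\end{equation}

Take first $F_1=F$. By Solomon's induction theorem, $1=\sum_ia_i\Ind_{E_i}^F1$ with each $F'/E_i$ solvable. In particular $\sum a_i[E_i:F]=1$. Put $f_i=f_{\Pi_{E_i}}$ and $\Omega=\prod_i\langle f_i,f_i\rangle^{a_i}$. Write $L(s,\pi\otimes\varrho)$ for the $L$-function with the Euler factors at $S$ supplied by $r\otimes\varrho$. For a character $\eta$ of $F$ of parity $\epsilon$, we get
\begin{equation}\label{eq:char}
L(m,\pi\otimes\eta)=\prod_iL(m,\Pi_{E_i}\otimes\eta_{E_i})^{a_i}\sim\pp^{ndm+w}\,\g(\eta)^n\,\Omega ,
\end{equation}
where $\eta_E=\eta\circ N_{E/F}$.

For general $\varrho$, choose $\eta$ of parity $\epsilon$ with $\eta^2=1$. Then $\varrho_0=\varrho\otimes\eta$ factors through a totally real extension, which we take as $F_1$. By Solomon's theorem and \cite[Proposition 1.5]{De73},
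\[
\varrho_0-(\dim\varrho)\cdot1=\sum_jb_j\Ind_{K_j}^F(\chi_j-1),
\]
where $b_j\in\Z$, each $F'/K_j$ is solvable, and $\chi_j$ is a character of $\Gal(F'/K_j)$. The $\chi_j$ have parity $0$, and $\det\varrho_0=\prod_j(\chi_j|_{\A^\times})^{b_j}$. By \eqref{eq:E},
\[
\frac{L(m,\pi\otimes\varrho)}{L(m,\pi\otimes\eta)^{\dim\varrho}}
=\prod_j\left(\frac{L(m,\Pi_{K_j}\otimes\chi_j\eta_{K_j})}{L(m,\Pi_{K_j}\otimes\eta_{K_j})}\right)^{b_j}
\sim\prod_j\g(\chi_j)^{nb_j}\sim\g(\det\varrho)^n .
\]
Here we used that $\g(\eta)^n$ is rational.

By local-global compatibility, each Euler polynomial at $S$ is a product of integral powers of automorphic Euler polynomials. It is therefore equivariant, and we may pass to $L^S$. Together with \eqref{eq:char}, this proves that \eqref{eq:genus} is equivariant. The $f_i$ are fixed by $\Aut(\C/\Q(\pi))$, so the quotient lies in $\Q(\pi,\varrho)$. This proves (1).

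Suppose $g\equiv1,2\pmod4$. The Spin weights lie in $\frac12+\Z$, so $\Pi_E$ is regular algebraic of symplectic type. By Jiang--Sun--Tian \cite[Theorem 1.1 and the remarks after it]{JST}, and since $4\mid n$, there are $\Omega^\pm_E\in\C^\times$ such that
\[
L(m,\Pi_E\otimes\chi)\in\pp^{(ndm+w)[E:F]}\,\g(\chi)^n\,\Omega_E^\pm\cdot\Q(\Pi_E,\chi),\qquad\pm=(-1)^{m-1/2+\epsilon},
\]
for critical $m$ and $\chi$ of parity $\epsilon$. For $m\neq1/2$ these values are nonzero, by the Euler product and the functional equation. Repeating the argument with this statement in place of \eqref{eq:E}, and with $\Omega^\pm=\prod_i(\Omega_{E_i}^\pm)^{a_i}$, proves (2).
\end{proof}

\end{document}
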